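\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Reg}{Regret}

\title{Online Gradient Descent with a Linear Optimization Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm for online convex optimization over any compact convex set $K\subseteq\R^d$ that calls a linear optimization oracle for $K$ at most once per round. For diameter $D$ and $G$-Lipschitz losses, its regret after $T$ rounds is $GD\sqrt T+\Ot(GDd^{3/2})$ with high probability. The leading term is that of projected gradient descent, and depends neither on the dimension nor on the shape of $K$. The algorithm queries the oracle in Gaussian directions, and maintains their covariance by the step-or-update principle of Dunagan--Harvey [STOC '07] and Vladu [STOC '23].

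Combined with a new lower bound, this has two consequences.
\begin{itemize}
\item With one oracle call per round, the minimax regret is $GD\,(\sqrt T+\min\{T^{3/4},d^{3/2}\})$, up to factors polylogarithmic in $d$. This answers the question of Hazan and Kale [ICML '12] for all dimensions and horizons.
\item Optimal regret over long horizons needs only $\Ot(d^3)$ oracle calls in total, a number polylogarithmic in $T$. At least $\Omega(d^2/\log^2d)$ calls are necessary.
\end{itemize}
\end{abstract}

\section{Introduction}

Projected gradient descent is the basic algorithm of online convex optimization \cite{Zin03,Haz16}. Its regret is optimal and does not depend on the dimension. However, it projects onto the feasible set in every round. For many sets, such as flow polytopes, matroid polytopes and nuclear norm balls, a projection costs much more than optimizing a linear function.

Hazan and Kale \cite{HK12} therefore introduced projection-free online learning, in which the learner may solve one linear optimization problem over the set per round. The problem to be solved is as follows.

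\begin{defn}[Online convex optimization]
Let $K\subseteq\R^d$ be a nonempty compact convex set of diameter at most $D$. In round $t=1,\dots,T$ the learner plays $x_t\in K$, and then receives a convex $G$-Lipschitz loss $f_t:\R^d\to\R$. It seeks to minimize
\[
\Reg=\sum_{t=1}^Tf_t(x_t)-\min_{u\in K}\sum_{t=1}^Tf_t(u).
\]
\end{defn}

The online Frank--Wolfe method of \cite{HK12} has regret $O(GDT^{3/4})$, while projections give $GD\sqrt T$. Better rates are known for special sets or special losses. For general instances, one can spread a cutting plane computation of each projection \cite{LSW15} over a block of $\Ot(d)$ rounds. This gives regret $\Ot(GD\sqrt{dT})$, which loses a factor $\sqrt d$ however long the horizon is. The loss arises because every projection is computed from scratch, although consecutive projections are close. This leaves the question:
\begin{center}
\textit{When does one linear optimization per round suffice to match projected gradient descent?}
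\end{center}

\subsection{Our Results}

We answer the question up to logarithmic factors. The first theorem shows that the dimension need only enter the regret additively.

\begin{thm}[informal]\label{thm:inf1}
There is a randomized learner that makes at most one oracle call per round, makes $\Ot(d^3)$ calls in total, and with high probability has regret $GD\sqrt T+\Ot(GDd^{3/2})$ against any adaptive adversary.
\end{thm}

\paragraph{The minimax regret.}
The additive term cannot be improved, because the rate $T^{3/4}$ is unavoidable until $T$ is about $d^2$.

\begin{thm}[informal]\label{thm:inf2}
If $T=O(d^2/\log^2d)$, every randomized learner that makes one oracle call per round has expected regret $\Omega(GDT^{3/4})$ on some fixed sequence of losses.
\end{thm}

Up to logarithmic factors, the minimax regret thus has three regimes. It grows as $T^{3/4}$ until $T=d^2$, stays at $d^{3/2}$ until $T=d^3$, and grows as $\sqrt T$ afterwards. The formal statements are Theorems \ref{thm:upper} and \ref{thm:lower} and Corollary \ref{cor:minimax}.

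\begin{table}[h]\small\centering
\begin{tabular}{|l|c|c|}
\hline
Method & Regret & Total oracle calls\\\hline
Online Frank--Wolfe \cite{HK12} & $T^{3/4}$ & $T$\\\hline
Cutting planes \cite{LSW15}, run in blocks & $\sqrt{dT}$ & $T$\\\hline
Theorem \ref{thm:upper} & $\sqrt T+d^{3/2}$ & $\min\{T,d^3\}$\\\hline
Lower bound (Corollary \ref{cor:minimax}) & $\sqrt T+\min\{T^{3/4},d^{3/2}\}$ & one per round\\\hline
\end{tabular}
\caption{Projection-free learning for general sets and Lipschitz convex losses, with $G=D=1$. Logarithmic factors are omitted.}
\end{table}

\paragraph{The total number of calls.}
Over a long horizon our learner almost never calls the oracle. For comparison, the lazy leader algorithm of Kalai and Vempala \cite{KV05} makes $O(\sqrt T)$ calls in expectation, for linear losses fixed in advance. We do not determine the optimal total exactly: a gap remains between $d^2$ and $d^3$.

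Our bounds concern oracle calls. In each round the learner also projects onto the convex hull of $\Ot(d^2)$ points that it already knows. This is an explicit quadratic program that does not involve $K$, but it takes more arithmetic than a Frank--Wolfe step.

\subsection{Our Techniques}

The design comes from the adaptive preconditioning of Dunagan and Harvey \cite{DH07}, in the form used by Vladu \cite{Vla23} for interior point methods. There, a matrix stands in for curvature that the algorithm cannot observe. Each iteration either makes an ordinary step, or exposes a direction that is used for a rank-one update. A determinant potential bounds the number of updates, and short steps allow one matrix to be carried along a changing problem. In our setting the unobserved object is the boundary of $K$, and the matrix determines where we probe it.

\paragraph{Gradient descent on an inner hull.}
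We run gradient descent, but project onto the hull $P_t$ of some points returned by the oracle. Let $r_t$ be the scaled correction made by this projection, and let $h$ denote support functions. Section \ref{sec:ogd} shows that the only additional regret is the \emph{deficit}
\[
h_K\Big(\sum_tr_t\Big)-\sum_th_{P_t}(r_t).
\]
So $P_t$ need not approximate $K$ in every direction. It only has to keep this one quantity small.

\paragraph{A preconditioner for the queries.}
We query the oracle at Gaussian perturbations of the accumulated correction, with covariance $H$. While the new corrections sum to a vector $\Delta$ that is short in the $H^{-1}$ norm, we keep stepping. Once $\Delta$ is no longer short, we move the mean by $\Delta$ and add a small multiple of $\Delta\Delta^\top$ to $H$. The determinant of $H$ shows that this happens $\Ot(d)$ times.

Increasing the noise in a perturbed-leader method normally costs regret. Here the shift and the added noise together move each perturbed point by $W\Delta$, for a random scalar $W$ that is almost always positive. Moving \emph{forward} along $\Delta$ can increase the deficit only through oracle answers that lie beyond the current hull. Section \ref{sec:main} turns this into a potential argument.

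\paragraph{Few answers lie beyond the hull.}
After $j$ samples from any distribution on the unit ball, a fresh sample exceeds their hull by $\Ot(\sqrt d/j)$ in expectation, simultaneously in all directions (Section \ref{sec:net}). Summing over $j$, each of the $\Ot(d)$ updates costs $\Ot(\sqrt d)$. This gives the term $d^{3/2}$.

\paragraph{The lower bound.}
We split the horizon into $n\approx\sqrt T$ blocks, and force the learner to average $\Omega(n)$ new vertices in each block. Making all these vertices orthogonal would take $n^2$ dimensions. A restricted isometry brings the dimension down to $O(n\log n)$ (Section \ref{sec:lower}).

\subsection{Related Work}

\paragraph{Projection-free online learning.}
Improvements over $T^{3/4}$ are known for polytopes, with factors depending on the polytope \cite{GH16}, for strongly convex sets \cite{WZ21,Mha22}, for smooth losses \cite{HM20}, and for smooth exp-concave losses \cite{GK23}. Garber and Kretzu \cite{GK22} combine gradient descent with approximate projections built from linear optimization. A separate line of work assumes a separation oracle \cite{GK22,Mha25}.

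\paragraph{Perturbed leaders and rare switching.}
Querying the oracle at a perturbed cumulative loss is due to Kalai and Vempala \cite{KV05}, and the view of it as smoothing is developed in \cite{ALST14}. The closest algorithm to ours is that of Hazan and Minasyan \cite{HM20}, who average perturbed leaders drawn with fixed isotropic noise. We adapt the noise and optimize over the hull of the samples. Counting recomputations by the growth of a determinant is familiar from linear bandits \cite{APS11}. Our sampling lemma combines the $\varepsilon$-net argument \cite{HW87} with its large-margin version \cite{SBWA98}.

\paragraph{Lower bounds.}
Offline lower bounds for Frank--Wolfe methods rest on the fact that sparse points of a simplex have large norm \cite{Jag13,Lan13}, and we use this idea too. Weibel, Gaillard, Koolen and Taylor \cite{WGKT25} give numerical evidence that $T^{3/4}$ is the best dimension-free rate for online Frank--Wolfe schemes. We claim no priority for that exponent in unrestricted dimension. The point of Theorem \ref{thm:inf2} is that dimension $O(\sqrt T\log T)$ suffices, which is what is needed to meet the upper bound.

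\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm, $\|y\|_{H^{-1}}^2=y^\top H^{-1}y$, and $s_+=\max\{s,0\}$. The support function of a compact set $P$ is $h_P(r)=\max_{v\in P}\ip rv$. Logarithms are natural. Given a failure probability $\delta\in(0,1]$, we put
\[
\Lambda=\log(30dT/\delta),
\]
and $\Ot$ hides powers of $\Lambda$. Arithmetic is exact.

\subsection{The Oracle Model}

The learner is given $d,T,D,G$ and one point $x_1\in K$. Its only other access to $K$ is an oracle that, on input $c\in\R^d$, returns a maximizer of $\ip c\cdot$ over $K$. Ties may be broken arbitrarily. The learner must be \emph{feasible}: on every instance, all its plays lie in $K$ with probability one.

For the upper bound, the learner sees only a subgradient $g_t$ of $f_t$ at $x_t$. The adversary may choose $f_t$ knowing $x_t$ and all random choices made so far. For the lower bound, the losses are fixed in advance and the learner sees all of $f_t$ after playing.

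In Sections \ref{sec:ogd}--\ref{sec:main} we translate and rescale so that $x_1=0$ and $D=G=1$. Then $K$ lies in the unit ball and $\|g_t\|\le1$.

\subsection{Short Gaussian Shifts}

The next lemma lets samples from one Gaussian speak for a nearby one. It is proved in Appendix \ref{app:shift}.

\begin{lem}\label{lem:shift}
Let $\xi\sim\N(0,H)$ with $H\succ0$, and let $\|b\|_{H^{-1}}\le1/(2\sqrt\Lambda)$. Every measurable function $\psi$ with values in $[0,R]$ satisfies
\[
\E\psi(\xi+b)\le e\cdot\E\psi(\xi)+Re^{-\Lambda}.
\]
\end{lem}

\subsection{Standard Facts}

\begin{fact}[\cite{Sau72,HW87}]\label{fact:sauer}
Open halfspaces cut out at most $(s+1)^{d+1}$ subsets of any $s$ points in $\R^d$.
\end{fact}

\begin{fact}[Perceptron bound \cite{Nov62}]\label{fact:perc}
Suppose finitely many vectors $y_i$ satisfy $\|y_i\|\le\varrho$ and $\ip{w^*}{y_i}\ge\beta>0$. Then some sum $w$ of at most $(\varrho\|w^*\|/\beta)^2$ of them, with repetitions allowed, satisfies $\ip w{y_i}>0$ for all $i$.
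\end{fact}

\begin{fact}[Restricted isometry \cite{BDDW08}]\label{fact:rip}
There is a constant $C_0$ with the following property. Let $2\le n\le M$ and $k\ge C_0n\log M$, and let $A\in\R^{k\times M}$ have independent uniform entries $\pm1/\sqrt k$. With probability at least $1/2$,
\begin{equation}\label{eq:rip}
\tfrac12\|p\|^2\le\|Ap\|^2\le2\|p\|^2\quad\text{for all $p$ with at most $n$ nonzero entries.}
\end{equation}
\end{fact}

\section{Gradient Descent on an Inner Hull}\label{sec:ogd}

We first find the cost of projecting onto subsets of $K$. Let $\eta=1/\sqrt T$. In round $t$, take any compact convex $P_t$ with $x_t\in P_t\subseteq K$. Let $x_{t+1}$ be the Euclidean projection of $x_t-\eta g_t$ onto $P_t$, and define the correction
\begin{equation}\label{eq:r}
r_t=(x_t-\eta g_t-x_{t+1})/\eta.
\end{equation}

\begin{lem}\label{lem:ogd}
We have $\|r_t\|\le1$ and $\ip{r_t}{x_{t+1}}=h_{P_t}(r_t)$. Moreover,
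\[
\Reg\le\sqrt T+h_K\Big(\sum_{t=1}^Tr_t\Big)-\sum_{t=1}^Th_{P_t}(r_t).
\]
\end{lem}

\begin{proof}
Since $x_t\in P_t$, the distance from $x_t-\eta g_t$ to $P_t$ is at most $\eta$. Hence $\|r_t\|\le1$. Optimality of the projection gives $\ip{r_t}{v-x_{t+1}}\le0$ for all $v\in P_t$, which is the second claim.

For $u\in K$, square both sides of $x_t-u-\eta g_t=x_{t+1}-u+\eta r_t$ to get
\[
\ip{g_t}{x_t-u}=\frac{\|x_t-u\|^2-\|x_{t+1}-u\|^2}{2\eta}+\frac\eta2\big(\|g_t\|^2-\|r_t\|^2\big)+\ip{r_t}u-h_{P_t}(r_t).
\]
The left side is at least $f_t(x_t)-f_t(u)$. Sum over $t$ and use $\frac1{2\eta}+\frac{\eta T}2=\sqrt T$.
\end{proof}

One additional coordinate lets us track both parts of the deficit together. For $v\in\R^d$ put $\hat v=(v,-1)$. For $z=(c,\ell)\in\R^{d}\times\R$ define
\[
F(z)=\max_{v\in K}\ip z{\hat v}=h_K(c)-\ell.
\]
Let $v(z)$ be the oracle's answer on input $c$, and let $\hat v(z)$ be its lift. The maximizer is unique for almost every $c$, so tie-breaking does not affect Gaussian queries. Finally put $\rho_t=(r_t,\ip{r_t}{x_{t+1}})$. Lemma \ref{lem:ogd} then says
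\begin{equation}\label{eq:lift}
\|\rho_t\|\le\sqrt2,\qquad\ip{\rho_t}{\hat v}=\ip{r_t}v-h_{P_t}(r_t),\qquad\Reg\le\sqrt T+F\Big(\sum_{t=1}^T\rho_t\Big).
\end{equation}

\section{Covering a Distribution with a Sampled Hull}\label{sec:net}

The correction $r_t$ depends on the hull, and the adversary can steer it. We therefore need a guarantee for sampled hulls that holds in all directions at once.

\begin{lem}\label{lem:net}
Let $\mu$ be a distribution on the unit ball of $\R^d$. Let $v_1,\dots,v_T$ be independent samples from $\mu$, and put $h_j(r)=\max_{i\le j}\ip r{v_i}$. With probability at least $1-\delta/T$, the following hold for all $j\le T$.
\begin{enumerate}
\item For every $r\in\R^d$, $\ \Pr_{v\sim\mu}[\ip rv>h_j(r)]\le8(d+1)\Lambda/j$.
\item For every $r$ with $\|r\|\le1$, $\ \E_{v\sim\mu}(\ip rv-h_j(r))_+\le300\sqrt d\,\Lambda/j$.
\end{enumerate}
\end{lem}

The first part is the usual $\varepsilon$-net bound. The second part saves a factor $\sqrt d$, because the mass lying more than $\gamma$ beyond the hull is $O(\min\{d,\gamma^{-2}\}\Lambda/j)$. The proof is in Appendix \ref{app:net}.

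\section{Learning with an Adaptive Preconditioner}\label{sec:main}

\subsection{Setup}

Algorithm \ref{alg} uses the parameters
\[
\theta=\frac1{8\sqrt\Lambda},\qquad N=\frac{5(d+1)\Lambda}{\theta^4},\qquad m=\lceil480(d+1)\Lambda N\rceil.
\]
Thus $N=O(d\Lambda^3)$ and $m=O(d^2\Lambda^4)$.

\begin{algorithm}[h]
\begin{algorithmic}[1]
\State $z\gets0$, $\Delta\gets0$, $H\gets2\theta^{-2}I_{d+1}$, $S\gets\{x_1\}$, $j\gets0$
\For{$t=1,\dots,T$}
\State play $x_t$ and receive $g_t$
\If{$j<m$}
\State draw $\xi\sim\N(0,H)$, add $v(z+\xi)$ to $S$, and set $j\gets j+1$\Comment{one oracle call}
\EndIf
\State $P_t\gets\conv S$, and $x_{t+1}\gets$ projection of $x_t-\eta g_t$ onto $P_t$\Comment{step}
\State compute $r_t$ by \eqref{eq:r}, and set $\Delta\gets\Delta+(r_t,\ip{r_t}{x_{t+1}})$
\If{$\|\Delta\|_{H^{-1}}\ge\theta$}\Comment{update}
\State $z\gets z+\Delta$, $H\gets H+\theta^2\Delta\Delta^\top$
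\State $\Delta\gets0$, $S\gets\{x_{t+1}\}$, $j\gets0$
\EndIf
\EndFor
\end{algorithmic}
\caption{Step-or-update gradient descent.\label{alg}}
\end{algorithm}

By induction $x_t\in P_t\subseteq K$, so the learner is feasible and \eqref{eq:lift} applies. An \emph{epoch} is a maximal run of rounds that start with the same $z$ and $H$. If the last epoch does not end in an update, we append one for the analysis. The final value of $z$ is then $\sum_t\rho_t$.

\paragraph{Invariant.}
At all times $\|\Delta\|_{H^{-1}}\le2\theta$. Indeed, $H\succeq2\theta^{-2}I$ gives $\|\rho_t\|_{H^{-1}}\le\theta$, and the norm of $\Delta$ is below $\theta$ at the start of each round.

\begin{lem}\label{lem:epochs}
There are at most $\min\{N,T\}$ epochs.
\end{lem}

\begin{proof}
Each update made by the algorithm multiplies $\det H$ by $1+\theta^2\|\Delta\|_{H^{-1}}^2\ge1+\theta^4$. The Euclidean lengths of the vectors $\Delta$ used in updates sum to at most $\sqrt2\,T$. Hence
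\[
H\preceq(2\theta^{-2}+2\theta^2T^2)I\preceq(1+T^2)\cdot2\theta^{-2}I.
\]
The number of updates is therefore at most
\[
\frac{(d+1)\log(1+T^2)}{\log(1+\theta^4)}\le\frac{4(d+1)\Lambda}{\theta^4}\le N-1.
\]
The bound $T$ holds because each epoch contains a round.
\end{proof}

\subsection{The Cost of an Update}

Set $R=8000N\sqrt d\,\Lambda^2$ and $\chi(s)=\min\{R,s_+\}$. The function $\chi$ is nondecreasing. For all real $a,b$ and all $w\in[0,2]$ it satisfies
\begin{equation}\label{eq:chi}
\chi(a)-\chi(b)\le\chi(a-b),\qquad\chi(wa)\le2\chi(a),\qquad\chi(a+b)\le a_++R\cdot\mathbf 1[b>0].
\end{equation}
Our potential is a smoothed and clipped deficit:
\[
\Psi(z,H)=\E_{\xi\sim\N(0,H)}\,\chi(F(z+\xi)).
\]
The clipping limits the effect of rare oracle answers. This is what allows the learner to stop sampling after $m$ calls in an epoch.

\begin{lem}[Rank-one update]\label{lem:update}
Fix $z$, $H\succ0$ and $\Delta$ with $\|\Delta\|_{H^{-1}}\le2\theta$. Let $\mu$ be the law of $v(z+\xi)$ for $\xi\sim\N(0,H)$. Then
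\[
\Psi(z+\Delta,H+\theta^2\Delta\Delta^\top)-\Psi(z,H)\le6\,\E_{v\sim\mu}\,\chi(\ip\Delta{\hat v})+3Re^{-\Lambda}.
\]
\end{lem}

\begin{proof}
Let $W\sim\N(1,\theta^2)$ be independent of $\xi$, and put $Y=z+\xi+W\Delta$. Then $Y$ has law $\N(z+\Delta,H+\theta^2\Delta\Delta^\top)$. So the left side equals $\E[\chi(F(Y))-\chi(F(z+\xi))]$.

We have $F(Y)=\ip Y{\hat v(Y)}$ and $F(z+\xi)\ge\ip{z+\xi}{\hat v(Y)}$. Therefore
\[
F(Y)-F(z+\xi)\le W\ip\Delta{\hat v(Y)}.
\]
Define $\psi(y)=\chi(\ip\Delta{\hat v(z+y)})$. When $W\in[0,2]$, \eqref{eq:chi} gives
\[
\chi(F(Y))-\chi(F(z+\xi))\le2\psi(\xi+W\Delta).
\]
Otherwise the difference is at most $R$, and this case has probability at most $2e^{-1/(2\theta^2)}\le e^{-\Lambda}$.

For each $w\in[0,2]$ we have $\|w\Delta\|_{H^{-1}}\le4\theta=1/(2\sqrt\Lambda)$. Lemma \ref{lem:shift} gives $\E\psi(\xi+w\Delta)\le e\,\E\psi(\xi)+Re^{-\Lambda}$. The claim follows since $2e\le6$.
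\end{proof}

Condition on the history at the start of an epoch. This fixes $z$, $H$ and $\mu$. We may think of $T$ independent samples from $\mu$ as drawn at that moment, of which the algorithm reveals an initial segment. Call the epoch \emph{good} if these samples satisfy the conclusion of Lemma \ref{lem:net}. By a union bound, all epochs are good with probability at least $1-\delta$.

\begin{lem}\label{lem:good}
The update that ends a good epoch increases $\Psi$ by at most
\[
1800\sqrt d\,\Lambda^2+\frac R{10N}+3Re^{-\Lambda}.
\]
\end{lem}

\begin{proof}
Fix the outcome of the epoch, and renumber its rounds $1,\dots,\tau$. The hull in round $j$ contains the first $\min\{j,m\}$ samples. Put $r'=\sum_{m<j\le\tau}r_j$. By \eqref{eq:lift} and the subadditivity of $h_m$, every $v$ satisfies
\[
\ip\Delta{\hat v}\le\sum_{j\le\min\{\tau,m\}}\big(\ip{r_j}v-h_j(r_j)\big)+\big(\ip{r'}v-h_m(r')\big),
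\]
where the last term is omitted if $\tau\le m$.

Apply the last inequality of \eqref{eq:chi}, and then both parts of Lemma \ref{lem:net}. That lemma holds for all directions, so the dependence of the $r_j$ on the samples does not matter. We get
\[
\E_{v\sim\mu}\,\chi(\ip\Delta{\hat v})\le\sum_{j=1}^T\frac{300\sqrt d\,\Lambda}j+R\cdot\frac{8(d+1)\Lambda}m\le300\sqrt d\,\Lambda^2+\frac R{60N}.
\]
By the invariant, Lemma \ref{lem:update} applies and gives the claim.
\end{proof}

\subsection{The Regret Bound}

\begin{thm}\label{thm:upper}
Algorithm \ref{alg} makes at most one oracle call per round, and $O(d^3\Lambda^7)$ calls in total. Against any adaptive adversary, with probability at least $1-\delta$,
\[
\Reg\le GD\sqrt T+O\big(GD\,d^{3/2}\Lambda^5\big),\qquad\Lambda=\log(30dT/\delta).
\]
\end{thm}

\begin{proof}
There are at most $N$ epochs with at most $m$ calls each, which bounds the total.

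Suppose all epochs are good. Since $F(\xi)\le\sqrt2\|\xi\|$, the initial potential is at most $2\sqrt{d+1}/\theta\le N$. By Lemmas \ref{lem:epochs} and \ref{lem:good}, the final $z$ and $H$ satisfy
\[
\Psi(z,H)\le N+1800N\sqrt d\,\Lambda^2+\frac R{10}+3Te^{-\Lambda}R\le\frac R4+\frac R{10}+\frac R{10}<\frac R2.
\]
On the other hand, $F(z+\xi)\ge F(z)+\ip\xi{\hat v(z)}$, and the last term is nonnegative with probability at least $1/2$. So $F(z)\ge R$ would imply $\Psi(z,H)\ge R/2$. Hence
\[
F\Big(\sum_t\rho_t\Big)=F(z)<R=O(d^{3/2}\Lambda^5).
\]
Now apply \eqref{eq:lift} and undo the normalization.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

The lower bound is stated for a total budget of calls, which the learner may spend at any time.

\begin{thm}\label{thm:lower}
There is a constant $C$ with the following property. Let $2\le n\le T$ and $d\ge Cn\log n$. For every feasible randomized learner that makes at most $n^2/800$ oracle calls, there are a polytope, an oracle for it, and a fixed sequence of losses such that
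\[
\E\Reg\ge\frac{GDT}{160\sqrt n}.
\]
\end{thm}

By scaling we may take $D=4$ and $G=2$. We must then prove the bound $T/(20\sqrt n)$.

\paragraph{The polytope.}
Put $M=400n^4$, and let $A\in\R^{k\times M}$ have unit columns $a_1,\dots,a_M$. For $J=(j_1,\dots,j_n)\in[M]^n$ define $u_J=n^{-1/2}\sum_la_{j_l}$. Call $J$ \emph{admissible} if its entries are distinct and
\begin{equation}\label{eq:adm}
\big|\sqrt n\,\ip{a_j}{u_J}-\mathbf 1[j\in J]\big|\le\tfrac14\quad\text{for all }j\in[M].
\end{equation}
The next two lemmas are proved in Appendix \ref{app:lower}.

\begin{lem}\label{lem:matrix}
For some $k=O(n\log n)$ there is a matrix $A$ with unit columns that satisfies \eqref{eq:rip}, and for which a uniformly random $J$ is admissible with probability at least $1-1/200$.
\end{lem}

\begin{lem}\label{lem:sparse}
Suppose $A$ satisfies \eqref{eq:rip}. If a probability vector $p\in\R^M$ puts mass at least $1/4$ on a set of at most $n/400$ indices, then $\|Ap\|-\sqrt{2/n}\ge1/(2\sqrt n)$.
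\end{lem}

Fix the matrix from Lemma \ref{lem:matrix}, and choose $C$ so that $2k\le d$. In $\R^{2k}\subseteq\R^d$ let
\[
\V=\{(u_J,a_j):J\text{ admissible},\ j\in[M]\},\qquad K=\conv\V.
\]
By \eqref{eq:rip}, the points of $\V$ have norm at most $\sqrt3$, so $K$ has diameter at most $4$. Fix an order on $\V$, and let $x_1$ be its first point. The oracle returns the first maximizer in this order.

\paragraph{The losses.}
Draw $J=(j_1,\dots,j_n)$ uniformly from $[M]^n$. Form $n$ consecutive blocks of $\lfloor T/n\rfloor$ rounds, and give any remaining rounds the zero loss. Throughout block $l$ use the convex $2$-Lipschitz loss
\begin{equation}\label{eq:loss}
f(u,w)=\Big(\frac3{4\sqrt n}-\ip{a_{j_l}}u\Big)_++\Big(\|w\|-\sqrt{2/n}\Big)_+.
\end{equation}
The first term asks for vertices that match $j_l$. The second asks for an average of many vertices.

Call a point \emph{known} if it is $x_1$ or has been returned by the oracle.

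\begin{lem}\label{lem:hull}
With probability one, each play is a convex combination of points known at that time.
\end{lem}

\begin{proof}
For each $S\subseteq\V$ containing $x_1$, consider the set $\conv S$, with the oracle that returns the first maximizer in $S$. There are finitely many pairs $(S,J)$. So for almost every random seed, the learner is feasible on all these instances.

Fix such a seed and run the learner on $K$ until it plays $x_t$. Let $S$ be the set of known points. For each query made so far, the first maximizer in $\V$ belongs to $S$, and is therefore the first maximizer in $S$. Thus the run on $\conv S$ is identical up to this moment, and feasibility gives $x_t\in\conv S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Call a known point \emph{old} for block $l$ if it was known before the first loss of that block was revealed. Call it \emph{new} for block $l$ if it is not old but becomes known before the first loss of the next block, or before the game ends when $l=n$.

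There are at most $n^2/800+1\le n^2$ old points, and they are independent of $j_l$. Each has the form $(u_{J'},a_j)$ for a sequence $J'$ of $n$ indices. Hence the probability that $j_l$ occurs in the sequence of some old point is at most $n^3/M$. Let $\mathcal E$ be the event that this happens in no block, and that $J$ is admissible. Then
\[
\Pr[\mathcal E]\ge1-\frac{n^4}M-\frac1{200}\ge0.99.
\]

\emph{The comparator.} Let $\bar w=\frac1n\sum_{j\le n}a_j$, so that $\|\bar w\|\le\sqrt{2/n}$ by \eqref{eq:rip}. For every admissible $J'$, the point $(u_{J'},\bar w)$ lies in $K$. By \eqref{eq:adm} it has loss at most $1/\sqrt n$ in each round. Since the losses are nonnegative, the regret is always at least $-T/\sqrt n$. On $\mathcal E$, the point $(u_J,\bar w)$ has zero loss in every round.

\emph{The learner.} Assume $\mathcal E$ holds. By the budget on calls, at least $n/2$ blocks have at most $n/400$ new points. Consider a play $(u,w)$ in such a block $l$. By Lemma \ref{lem:hull} it is a convex combination of old and new points. Let $\pi$ be the total weight of the new ones.

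If $\pi\le1/4$, then \eqref{eq:adm} gives
\[
\ip{a_{j_l}}u\le\frac{1/4+\pi}{\sqrt n}\le\frac1{2\sqrt n},
\]
so the first term of \eqref{eq:loss} is at least $1/(4\sqrt n)$. If $\pi>1/4$, then $w=Ap$ for a vector $p$ as in Lemma \ref{lem:sparse}, so the second term is at least $1/(2\sqrt n)$.

On $\mathcal E$ the regret is therefore at least
\[
\frac n2\cdot\Big\lfloor\frac Tn\Big\rfloor\cdot\frac1{4\sqrt n}\ge\frac T{16\sqrt n}.
\]
The expected regret is at least $(0.99/16-0.01)\,T/\sqrt n\ge T/(20\sqrt n)$. Some fixed $J$ attains this bound.
\end{proof}

Taking $n=\Theta(d/\log d)$ shows that, for large $d$ and $T\ge d$, any learner with regret $o(GDT/\sqrt d)$ needs $\Omega(d^2/\log^2d)$ calls in total. We end with the characterization announced in the introduction.

\begin{cor}\label{cor:minimax}
Let $\mathcal R(d,T)$ be the minimax expected regret with one oracle call per round, for $G=D=1$. There are constants $c,C'>0$ such that for all $d$ and $T$,
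\[
c\Big(\sqrt T+\min\Big\{T^{3/4},\frac{d^{3/2}}{\log^{3/2}(2d)}\Big\}\Big)\le\mathcal R(d,T)\le C'\Big(\sqrt T+\min\big\{T^{3/4},\,d^{3/2}\log^5(2d)\big\}\Big).
\]
This holds for both oblivious and adaptive adversaries.
\end{cor}

\begin{proof}
We use two published bounds. Online Frank--Wolfe has regret $O(GDT^{3/4})$ with one call per round \cite{HK12}, \cite[Chapter 7]{Haz16}. Every learner has expected regret $\Omega(GD\sqrt T)$ on an interval with random linear losses \cite[Chapter 3]{Haz16}.

For the upper bound, apply Theorem \ref{thm:upper} with $\delta=1/T$. The regret never exceeds $T$, so its expectation is at most $\sqrt T+O(d^{3/2}\log^5(2dT))$. If $T\le d^4$, the last term is $O(d^{3/2}\log^5(2d))$. If $T>d^4$, it is $O(T^{3/8}\log^5(2T))=O(\sqrt T)$. Use the better of this learner and online Frank--Wolfe.

For the lower bound, let $T_0=\min\{T,\lfloor c_0d^2/\log^2(2d)\rfloor\}$ for a small constant $c_0$. If $T_0<1000$, the bound $\Omega(\sqrt T)$ suffices. Otherwise $n=\lceil\sqrt{800T_0}\rceil$ satisfies $n\le T_0$ and $Cn\log n\le d$. Apply Theorem \ref{thm:lower} to the first $T_0$ rounds, and use zero losses afterwards. This gives regret $\Omega(T_0^{3/4})$. Combining it with the bound $\Omega(\sqrt T)$ completes the proof.
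\end{proof}

\appendix

\section{Proofs from Section \ref{sec:prelim}}\label{app:shift}

\begin{proof}[Proof of Lemma \ref{lem:shift}]
Let $\alpha=\|b\|_{H^{-1}}$, which we may assume is positive. The logarithm of the density of $\N(b,H)$ relative to $\N(0,H)$ is $L(y)=b^\top H^{-1}y-\alpha^2/2$. Hence
\[
\E\big[\psi(\xi+b)\,\mathbf 1[L(\xi+b)\le1]\big]\le e\,\E\psi(\xi).
\]
The variable $L(\xi+b)$ has law $\N(\alpha^2/2,\alpha^2)$. Since $\alpha^2\le1/(4\Lambda)\le1/4$, it exceeds $1$ with probability at most
\[
\exp\Big(-\frac{(1-\alpha^2/2)^2}{2\alpha^2}\Big)\le e^{-\Lambda}.
\]
This event contributes at most $Re^{-\Lambda}$.
\end{proof}

\section{Proofs from Section \ref{sec:net}}\label{app:net}

\begin{proof}[Proof of Lemma \ref{lem:net}]
Fix $j\le T$ and $\gamma\in[0,2)$. Put $\kappa=d+1$ if $\gamma=0$, and $\kappa=16/\gamma^2$ otherwise. In both cases $\kappa\ge2$. Let $p=8\kappa\Lambda/j$ and
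\[
B_r=\{v:\ip rv>h_j(r)+\gamma\}.
\]
We first show that
\begin{equation}\label{eq:tail}
\Pr\big[\exists r:\ \|r\|\le1,\ \mu(B_r)>p\big]\le2e^{-3\Lambda}.
\end{equation}

\paragraph{A second sample.}
Draw independent $v_1',\dots,v_j'$ from $\mu$. Suppose $\mu(B_r)>p$. Since $pj\ge8$, Chebyshev's inequality shows that at least $pj/2$ of the $v_i'$ lie in $B_r$ with probability at least $1/2$. So the probability in \eqref{eq:tail} is at most $2\Pr[\mathcal E']$, where $\mathcal E'$ is the event that some $B_r$ with $\|r\|\le1$ contains at least $pj/2$ of the $v_i'$.

\paragraph{Counting witnesses.}
We construct a family of at most $e^{\kappa\Lambda}$ sets that depends only on the unordered collection of the $2j$ points. On $\mathcal E'$, one of its members will contain no $v_i$ and at least $pj/2$ of the $v_i'$.

For $\gamma=0$, take the subsets cut out by open halfspaces. By Fact \ref{fact:sauer} there are at most $(2j+1)^{d+1}\le e^{\kappa\Lambda}$ of them.

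For $\gamma>0$, take the sets $\{v:\ip w{\hat v}>0\}$, where $w$ is a signed sum of at most $\kappa$ of the $2j$ lifted points. There are at most $(4j+1)^\kappa\le e^{\kappa\Lambda}$ of them. To see that they suffice, let $r$ witness $\mathcal E'$. Then $-1\le h_j(r)<1-\gamma$, so $w^*=(r,h_j(r)+\gamma/2)$ has norm at most $\sqrt2$. Its inner product is at least $\gamma/2$ with each $-\hat v_i$, and with each $\hat v_i'$ for which $v_i'\in B_r$. All these vectors have norm at most $\sqrt2$. Fact \ref{fact:perc} gives the required $w$ as a sum of at most $16/\gamma^2$ of them.

\paragraph{Random swaps.}
Swap $v_i$ and $v_i'$ with probability $1/2$, independently for each $i$. This changes neither the joint law nor the family. Given the unordered pairs, a fixed member of the family contains no $v_i$ and at least $pj/2$ of the $v_i'$ with probability at most $2^{-pj/2}$. Thus
\[
\Pr[\mathcal E']\le e^{\kappa\Lambda}2^{-4\kappa\Lambda}\le e^{-3\Lambda},
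\]
which proves \eqref{eq:tail}.

\paragraph{Integrating the tails.}
Apply \eqref{eq:tail} for all $j\le T$, with $\gamma=0$ and with each $\gamma_i=2^i/\sqrt d<2$, $i\ge0$. There are at most $3d$ values of $\gamma$, so the total failure probability is at most $6dTe^{-3\Lambda}\le\delta/T$.

The case $\gamma=0$ gives part 1, since that statement is invariant under positive scaling of $r$. For part 2, note that $\ip rv-h_j(r)\le2$. Integrate its tail over $[0,1/\sqrt d]$ and over the intervals $[\gamma_i,2\gamma_i]$:
\[
\E_{v\sim\mu}(\ip rv-h_j(r))_+\le\frac{8\Lambda}j\Big(\frac{d+1}{\sqrt d}+\sum_{i\ge0}\frac{16}{\gamma_i}\Big)\le\frac{272\sqrt d\,\Lambda}j.\qedhere
\]
\end{proof}

\section{Proofs from Section \ref{sec:lower}}\label{app:lower}

\begin{proof}[Proof of Lemma \ref{lem:matrix}]
Let $k=\lceil\max\{C_0n\log M,\ 32n\log(3200M)\}\rceil$, and draw $A$ as in Fact \ref{fact:rip}. Its columns are unit vectors.

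Fix $J$ with distinct entries, and fix $j\in[M]$. The quantity inside the absolute value in \eqref{eq:adm} is $\sum_{l:j_l\ne j}\ip{a_j}{a_{j_l}}$. Conditioned on $a_j$, this is $1/k$ times a sum of at most $nk$ independent signs. By Hoeffding's inequality, its absolute value exceeds $1/4$ with probability at most $2e^{-k/(32n)}\le1/(1600M)$.

A random $J$ has a repeated entry with probability at most $n^2/(2M)\le1/3200$. So, over the choice of both $A$ and $J$, admissibility fails with probability at most $1/1000$. By Markov's inequality, with probability at least $4/5$ over $A$, at most a $1/200$ fraction of the sequences $J$ are inadmissible. This event intersects the event of Fact \ref{fact:rip}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
We use the sorting argument of Cand\`es, Romberg and Tao \cite{CRT06}. Write $p=p^{(0)}+p^{(1)}+\cdots$, where $p^{(0)}$ holds the $n$ largest entries, $p^{(1)}$ holds the next $n$, and so on. For $i\ge1$, each entry of $p^{(i)}$ is at most $\|p^{(i-1)}\|_1/n$. Hence $\sum_{i\ge1}\|p^{(i)}\|\le1/\sqrt n$.

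The hypothesis and the Cauchy--Schwarz inequality give $\|p^{(0)}\|\ge\frac14\sqrt{400/n}=5/\sqrt n$. By \eqref{eq:rip},
\[
\|Ap\|-\sqrt{2/n}\ge\frac{\|p^{(0)}\|}{\sqrt2}-\sqrt2\sum_{i\ge1}\|p^{(i)}\|-\sqrt{2/n}\ge\frac{5/\sqrt2-2\sqrt2}{\sqrt n}\ge\frac1{2\sqrt n}.\qedhere
\]
\end{proof}

\end{document}
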